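\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Uniqueness of shrinking K\"ahler-Ricci solitons]{A note on the uniqueness of complete shrinking gradient K\"ahler-Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that two complete shrinking gradient K\"ahler-Ricci solitons with the same soliton vector field differ by a biholomorphism. Nothing is assumed about their curvature, asymptotics or symmetries. Combined with the uniqueness of the vector field, due to Conlon and Deruelle, this shows that a complex manifold carries at most one such soliton up to biholomorphism. Thus the theorem of Tian and Zhu holds on all non-compact manifolds. The proof exploits the fact that the soliton flow contracts the manifold onto a compact set.
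\end{abstract}

\maketitle

The purpose of this note is to prove:

\begin{thm}\label{main}
Let $\omega_0$ and $\omega_1$ be complete shrinking gradient K\"ahler-Ricci solitons on a connected complex manifold $M^n$.
\begin{enumerate}
\item[(a)] If they have the same soliton vector field $Z$, then $\Phi^*\omega_1=\omega_0$ for a biholomorphism $\Phi$ of $M$ which preserves $Z$.
\item[(b)] In all cases $\Phi^*\omega_1=\omega_0$ for some biholomorphism $\Phi$ of $M$.
\end{enumerate}
\end{thm}

Here a K\"ahler metric $\omega=\sqrt{-1}g_{\alpha\bar\beta}\,dz^\alpha\wedge d\bar z^\beta$ is called a {\it shrinking gradient K\"ahler-Ricci soliton} if, for some real function $f$,
\begin{equation}\label{soliton}
R_{\alpha\bar\beta}+f_{\alpha\bar\beta}=g_{\alpha\bar\beta}
\end{equation}
and the {\it soliton vector field} $Z=g^{\alpha\bar\beta}f_{\bar\beta}\p_\alpha$ is holomorphic. For compact $M$, Theorem \ref{main} is due to Tian and Zhu \cite{TZ1,TZ2}, so from now on $M$ is non-compact and $\omega$ is complete. Earlier results in this case are described in the remarks at the end.

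Put $X=\re Z$, $Y=\im Z$, $\Delta=g^{\alpha\bar\beta}\p_\alpha\p_{\bar\beta}$ and $\mu=e^{-f}\omega^n$. The field $Y$ is Killing and $Yf=0$. The function $\Delta f-|\p f|^2+f$ is constant, and we normalize $f$ so that it vanishes. Then
\begin{equation}\label{div}
\Lie_X\mu=-f\mu,\qquad \Lie_Y\mu=0 .
\end{equation}
The scalar curvature $R$ is non-negative \cite{Ch} and $f\to+\infty$ at infinity \cite{CZ}. Since $R+|\p f|^2=f+n$, we have
\begin{equation}\label{Xf}
0\le Xf=|\p f|^2\le f+n .
\end{equation}
The flow of $Y$ fixes the minimum points of $f$, so its closure in the isometry group is a compact torus $T$ of biholomorphisms. We call an object {\it invariant} if it is preserved by the flow of $Y$, or equivalently by $T$.

The flow $\gamma_s$ of $X$ has the following properties.
\begin{enumerate}
\item[(i)] It is defined for all $s\in\R$ and consists of biholomorphisms.
\item[(ii)] There is a proper continuous plurisubharmonic function $\rho\ge0$, of class $C^2$ where it is positive, such that $\rho\circ\gamma_s=e^s\rho$.
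\item[(iii)] The maps $\gamma_{-s}$ attract $M$ to the compact set $\{\rho=0\}$ as $s\to\infty$. In particular every orbit meets $K=\{\rho\le1\}$.
\end{enumerate}
Property (i) follows from \eqref{Xf} and the properness of $f$, and (iii) follows from (ii). For (ii) we use the theorem of Sun and Zhang \cite{SZ} that $M$ is a polarized Fano fibration. In particular $M$ maps properly and equivariantly onto an affine cone on which $Z$ has positive weights. Pulling back homogeneous generators of the coordinate ring of the cone gives the form in which we need their result.

\begin{thm}[\cite{SZ}]\label{SZ}
There is a proper holomorphic map $u=(u_1,\dots,u_N):M\to\C^N$ such that $Zu_l=a_lu_l$ with constants $a_l>0$.
\end{thm}

Now $\rho=(\sum_l|u_l|^{2p/a_l})^{1/p}$ satisfies (ii) if $p\ge2\max a_l$.

In \cite{CT}, Chau and Tam use the analogues of (i)--(iii) for steady and expanding solitons, where the attracting set is a point, to carry a local normal form over to the whole manifold. We use (i)--(iii) in the same way to extend estimates, projective immersions and local flows from $K$ to $M$. The first instance concerns measures.

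\begin{lem}\label{measure}
Let $\nu\ge0$ be a smooth form of top degree with $\Lie_X\nu=-m\nu$, where $m$ is a smooth function.
\begin{enumerate}
\item[(a)] If $m\ge b$ on $\{\rho\ge r\}$, where $r>0$, then for all $s\ge0$
$$\nu\{e^sr\le\rho\le e^{s+1}r\}\le e^{-bs}\,\nu\{r\le\rho\le er\}.$$
So if $m\to+\infty$ at infinity, all positive powers of $1+\rho$ lie in $L^1(\nu)$.
\item[(b)] If $h$ is $C^1$ and $h,\,hm,\,Xh\in L^1(\nu)$, then $\int (Xh)\,\nu=\int hm\,\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
The first set in (a) is the image of the second under $\gamma_s$, and $\gamma_s^*\nu\le e^{-bs}\nu$ on the second. Part (b) is Stokes' theorem when $h$ has compact support. In general multiply $h$ by $\chi(\rho/r)$, where $\chi\in C_c^\infty(\R)$ equals $1$ near $0$. The function $X(\chi(\rho/r))=(\rho/r)\chi'(\rho/r)$ is bounded independently of $r$, so we may let $r\to\infty$.
\end{proof}

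\begin{lem}\label{growth}
There is a constant $C$ with $C^{-1}\rho-C\le f\le C\rho+C$.
\end{lem}

\begin{proof}
By \eqref{Xf}, $(f+n)/\rho$ does not increase along the flow on $\{\rho\ge1\}$. This gives the upper bound.

Fix $b>\max(n,8)$ with $f<b$ on $K$, and $A>0$ with $\rho<Af$ on $\{f=b\}$. Let $w=\max(\rho-Af,0)$ on $\{f\ge b\}$ and $w=0$ elsewhere. It suffices to show that $w=0$. This function is locally Lipschitz, and it lies in $L^2(\mu)$ by Lemma \ref{measure}(a). The operator $\Delta-X$ is symmetric with respect to $\mu$, and on $\{f\ge b\}$
$$(\Delta-X)\rho\ge-\rho,\qquad(\Delta-X)f=-f .$$
Let $\theta\ge0$ be a cut-off function and $h=\theta w$. Testing the resulting inequality for $\rho-Af$ against $\theta^2w$ gives
$$\int|\p h|^2\mu\le\int h^2\mu+\int w^2|\p\theta|^2\mu .$$
On the other hand $\int fh^2\mu=\int X(h^2)\mu\le2\int h|\p h||\p f|\mu$, and $|\p f|^2\le2f$ on the support of $h$. By the Cauchy-Schwarz inequality, $\int fh^2\mu\le8\int|\p h|^2\mu$. Hence
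$$(b-8)\int\theta^2w^2\mu\le8\int w^2|\p\theta|^2\mu .$$
As $\omega$ is complete, we can let $\theta\to1$ with $\sup|\p\theta|\to0$. Thus $w=0$.
\end{proof}

The volume form $\mu$ is a Hermitian metric on $K_M^{-1}$, and \eqref{soliton} says that its curvature is $\omega$. That is, if $\mu=e^{-\psi}dV$ in a holomorphic chart with Lebesgue measure $dV$, then $\omega=\ddb\psi$. For $k\ge1$ let $H_k$ be the Hilbert space of holomorphic sections $\sigma$ of $K_M^{-k}$ with $\|\sigma\|^2=\int|\sigma|^2\mu<\infty$. Its Bergman function is $B_k=\sum_j|\sigma_j|^2$, where $\{\sigma_j\}$ is any orthonormal basis. Put $\ve_k=(2\pi)^nn!\,k^{-n}$. The next result goes back to Tian \cite{Ti}.

\begin{thm}[{\cite[Theorem 6.1.1]{MM}}]\label{bergman}
As $k\to\infty$, $\ve_kB_k\to e^f$ in $C^2$ on compact subsets of $M$.
\end{thm}

Indeed, the theorem cited gives the local asymptotic expansion of the Bergman function of $L^k\otimes E$ on a complete K\"ahler manifold $(M,\omega)$, provided that the curvature of $L$ is at least a positive multiple of $\omega$ and that of $K_M^{-1}\otimes E$ is at least $-C\omega$. We take $L=K_M^{-1}$, and for $E$ the trivial line bundle with metric $e^{-f}$. Both curvatures are then equal to $\omega$.

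A holomorphic section $\sigma\ne0$ of $K_M^{-k}$ is {\it homogeneous of weight} $\lambda\in\R$ if $\Lie_Z\sigma=k\lambda\sigma$. In this case $|\sigma|^2$ is invariant, and by \eqref{div}
\begin{equation}\label{transport}
|\sigma|^2(\gamma_sx)=|\sigma|^2(x)\exp\Big(k\int_0^s\big(\lambda-f(\gamma_rx)\big)\,dr\Big).
\end{equation}

\begin{lem}\label{sections}
{\rm(a)} If $\sigma$ is homogeneous of weight $\lambda$, then $\lambda\ge-n$ and $\sigma\in H_k$. With respect to the probability measure $|\sigma|^2\mu/\|\sigma\|^2$, the function $f$ has mean $\bar f=k\lambda/(k+1)$ and variance at most $(\bar f+n)/(k+1)$.

{\rm(b)} $H_k$ is the orthogonal Hilbert sum of its weight spaces. For $b\ge0$, those of weight at most $b$ have total dimension at most $C_b/\ve_k$.

{\rm(c)} Let $\{\sigma_j\}$ be a homogeneous orthonormal basis with weights $\lambda_j$. Given a compact set $Q$ and $\delta>0$, there are $C,c>0$ such that for all $k$ and all $x\in Q$
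$$\sum_{|\lambda_j-f(x)|\ge\delta}\ve_k|\sigma_j|^2(x)\le Ce^{-ck}.$$
\end{lem}

\begin{proof}
(a) The left side of \eqref{transport} stays bounded as $s\to-\infty$ by (iii). Since $f\ge-n$, this forces $\lambda\ge-n$. Lemma \ref{measure} applies to $\nu=|\sigma|^2\mu$ with $m=(k+1)f-k\lambda$. With Lemma \ref{growth} it shows that all polynomials in $f$ lie in $L^1(\nu)$. Taking $h=1$ and $h=m$ in Lemma \ref{measure}(b), we get $\int m\,\nu=0$ and
$$\int m^2\nu=(k+1)\int(Xf)\,\nu\le(k+1)\int(f+n)\,\nu.$$
These are the claims about the mean and the variance.

(b) The first assertion is the decomposition of the unitary representation of $T$ on $H_k$. By (a) and Markov's inequality, a unit section of weight at most $b$ has at least half of its mass in the compact set $Q=\{f+n\le2(b+n)\}$. So an orthonormal family of such sections has at most $2\int_QB_k\,\mu\le C_b/\ve_k$ members.

(c) Choose $s>0$ such that $|f(\gamma_rx)-f(x)|\le\delta/2$ for $x\in Q$ and $|r|\le s$. By \eqref{transport} the sum is at most $e^{-k\delta s/2}\ve_k\big(B_k(\gamma_sx)+B_k(\gamma_{-s}x)\big)$. Now use Theorem \ref{bergman}.
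\end{proof}

Suppose now that $\omega_0$ and $\omega_1$ have the same vector field $Z$. A subscript $i\in\{0,1\}$ will refer to $\omega_i$. The flow $\gamma_s$, the torus $T$ and the homogeneous sections depend only on $Z$, and we use the same $u$ and $\rho$ for both metrics. Define $\vp$ by $\mu_1=e^{-\vp}\mu_0$. Then $X\vp=f_1-f_0$ by \eqref{div}, so $|X\vp|\le C(1+\rho)$. Integrating outward from $K$ and using Lemma \ref{growth} again, we obtain
\begin{equation}\label{phi}
|\vp|\le C(1+\rho)\le C'(f_i+n+1),\qquad i=0,1.
\end{equation}

We will join approximations of $\mu_0$ and $\mu_1$ by explicit paths of volume forms. In each weight space of $K_M^{-k}$ choose a basis which is orthonormal for $\|\cdot\|_0$ and orthogonal for $\|\cdot\|_1$. Let $\{\sigma_j\}$ be the union of these bases and let $\lambda_j$ be the weights. Define $c_j$ and $p_{j,i}$ by
$$\|\sigma_j\|_1^2=e^{-kc_j},\qquad p_{j,i}=\ve_k|\sigma_j|_i^2/\|\sigma_j\|_i^2 .$$
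The dependence on $k$ is suppressed. The probability measures $P_i=\ve_k^{-1}p_{j,i}\,\mu_i$ satisfy $P_1=e^{kc_j-(k+1)\vp}P_0$. So Jensen's inequality gives
$$(k+1)\int\vp\,P_1\le kc_j\le(k+1)\int\vp\,P_0 .$$
By \eqref{phi} and Lemma \ref{sections}(a) it follows that
\begin{equation}\label{c}
|c_j|\le C(\lambda_j+n+1).
\end{equation}
Here and below $C$ is independent of $j$, $k$ and of the parameter $t\in[0,1]$.

From now on all sums over $j$ are restricted to the finitely many indices with $\lambda_j\le k$. By Theorem \ref{bergman} and Lemma \ref{sections}(c),
\begin{equation}\label{S}
S_i:=\sum_jp_{j,i}\to e^{f_i}\quad\text{locally uniformly as }k\to\infty .
\end{equation}
For large $k$ these sections therefore have no common zero on $K$, and hence none on $M$ by (iii). We only consider large $k$. Define
$$\vp_{k,t}=\frac1k\log\sum_je^{kc_jt}p_{j,0},\qquad\mu_{k,t}=e^{-\vp_{k,t}}\mu_0 .$$
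These are smooth and invariant. Since $e^{kc_j}p_{j,0}=e^{k\vp}p_{j,1}$, the end points of the path are
\begin{equation}\label{ends}
\mu_{k,i}=S_i^{-1/k}\mu_i,\qquad i=0,1 .
\end{equation}
The functions $q_j=e^{kc_jt-k\vp_{k,t}}p_{j,0}$ are non-negative and have sum $1$. Put
$$m=m_{k,t}=\sum_jq_j\lambda_j,\qquad W=m+n+1 ,$$
so that $-n\le m\le k$ and $W\ge1$. Write a dot for $\p/\p t$. From \eqref{div}, \eqref{transport} and \eqref{c} we find
\begin{equation}\label{basic}
\begin{gathered}
\Lie_X\mu_{k,t}=-m\,\mu_{k,t},\qquad Xm=k\sum_jq_j(\lambda_j-m)^2\ge0,\\
\dot\vp_{k,t}=\sum_jq_jc_j,\qquad|\dot\vp_{k,t}|\le CW .
\end{gathered}
\end{equation}

\begin{lem}\label{uniform}
The following hold uniformly in $t$ and in large $k$.
\begin{enumerate}
\item[(a)] $\vp_{k,t}$ is bounded on each compact set.
\item[(b)] $m\ge1$ outside a fixed compact set $D=\{\rho\le r_1\}$.
\item[(c)] $C^{-1}\le\int\mu_{k,t}\le C$, $\ \int m\,\mu_{k,t}=0$, and $\int_{\{\rho\ge r\}}W\mu_{k,t}\to0$ as $r\to\infty$.
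\end{enumerate}
\end{lem}

\begin{proof}
(a) The upper bound follows from \eqref{S}, \eqref{ends} and convexity in $t$. Given a compact set $Q$, take $b>1+\max_Qf_0$. For large $k$ we have $\sum_{\lambda_j\le b}p_{j,0}\ge e^{-n}/2$ on $Q$, by Theorem \ref{bergman} and Lemma \ref{sections}(c). The corresponding $c_j$ are bounded by \eqref{c}, and the lower bound follows. The finitely many values of $k$ left out for a given $Q$ do not affect the conclusion.

(b) Choose $r_0>0$ and $b$ such that $3\le f_0\le b-1$ on $\{\rho=r_0\}$. On this set $\sum_{2\le\lambda_j\le b}p_{j,0}\ge1$ for large $k$. By (a) and \eqref{c}, it follows that $\sum_{\lambda_j\ge2}q_j\ge e^{-Ck}$ there. As $Xm\ge0$, for $\rho(x)=r_0$ and $s\ge0$ we get
$$s\,m(\gamma_sx)\ge\int_0^sm(\gamma_rx)\,dr=\frac1k\log\sum_jq_j(x)e^{k\lambda_js}\ge2s-C .$$
Thus we may take $r_1=e^Cr_0$.

(c) By (a), (b) and Lemma \ref{measure}(a), the total mass is bounded as stated, and $\mu_{k,t}\{\rho\ge r\}\le C/r$ for $r\ge r_1$. Lemma \ref{measure}(b) with $h=1$ gives $\int m\,\mu_{k,t}=0$. Next take for $h$ a smooth function of $\rho$ which vanishes for $\rho\le r$, equals $1$ for $\rho\ge er$, and satisfies $0\le Xh\le2$. For $r\ge r_1$ this gives $\int_{\{\rho\ge er\}}m\,\mu_{k,t}\le2C/r$.
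\end{proof}

We can now define
$$F_k(t)=-\log\int\mu_{k,t},\qquad\nu_{k,t}=e^{F_k(t)}\mu_{k,t},\qquad\eta_{k,t}=\dot\vp_{k,t}-F_k'(t).$$
For fixed $k$, each $t$-derivative of $\vp_{k,t}$ of positive order is bounded on $M\times[0,1]$, so we may differentiate under the integral. Omitting subscripts, $\nu$ is a probability measure and
\begin{equation}\label{F}
F'=\int\dot\vp\,\nu,\qquad F''=\int(\ddot\vp-\eta^2)\,\nu,\qquad\dot\nu=-\eta\,\nu .
\end{equation}
Moreover \eqref{basic} and Lemma \ref{uniform}(c) give
\begin{equation}\label{eta}
\int W\nu=n+1,\qquad|F'|\le C,\qquad|\eta|\le CW,\qquad\int\eta\,\nu=0 .
\end{equation}

The next lemma holds because both limits in \eqref{S} are the same function of the respective soliton potentials.

\begin{lem}\label{slope}
We have $\int\mu_0=\int\mu_1$, and $F_k'(1)-F_k'(0)\to0$ as $k\to\infty$.
\end{lem}

\begin{proof}
Let either $d_j=1$ for all $j$, or $d_j=c_j$ for all $j$. Put $E_i=S_i^{-1}\sum_jd_jp_{j,i}$. Then $E_i$ is $1$ or $\dot\vp_{k,i}$, and $|E_i|\le CW$. We claim that in both cases
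\begin{equation}\label{claim}
\int E_1\,\mu_{k,1}-\int E_0\,\mu_{k,0}\to0 .
\end{equation}
This proves the lemma, because $F_k'$ is bounded and $\int\mu_{k,i}\to\int\mu_i$ by \eqref{S}, \eqref{ends} and Lemma \ref{uniform}(c).

Fix $b>0$ and a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,b]$ and to $0$ on $[b+1,\infty)$. Let $G(\lambda)=\chi(\lambda)e^{-\lambda}$ and $Q_i=\{f_i\le b+2\}$. On $Q_i$ the sum $\sum_j|d_j|p_{j,i}$ is bounded independently of $k$, and
$$\sum_j|G(\lambda_j)-G(f_i)|\,|d_j|\,p_{j,i}\to0\quad\text{uniformly}.$$
To see both facts, fix $0<\delta<1$. The terms with $|\lambda_j-f_i|\ge\delta$ contribute $O(ke^{-ck})$ by \eqref{c} and Lemma \ref{sections}(c). In the other terms $|d_j|\le C_b$ and $|G(\lambda_j)-G(f_i)|\le C_b\delta$. Using \eqref{S} and \eqref{ends} we conclude that
$$\int\chi(f_i)E_i\,\mu_{k,i}=\sum_jG(\lambda_j)d_j\int_{Q_i}p_{j,i}\,\mu_i+o(1).$$
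Only indices with $\lambda_j\le b+1$ contribute on the right, and there are $O(1/\ve_k)$ of them. For these, Lemma \ref{sections}(a) and Chebyshev's inequality give $\int_{Q_i}p_{j,i}\,\mu_i=\ve_k(1+O(1/k))$. Therefore
$$\int\chi(f_i)E_i\,\mu_{k,i}=\ve_k\sum_jG(\lambda_j)d_j+o(1),$$
and the sum on the right does not depend on $i$. Finally, by Lemma \ref{uniform}(c), $\int(1-\chi(f_i))|E_i|\,\mu_{k,i}\to0$ as $b\to\infty$, uniformly in $k$. This proves \eqref{claim}.
\end{proof}

To make use of Lemma \ref{slope} we need a background metric. We claim that $M$ has a complete invariant K\"ahler metric $\hat\omega$ in which $Z$ has bounded length. By Theorem \ref{bergman}, for some large $k$ the form $k\omega_0+\ddb\log B_k$ is positive on $K$, where $B_k$ is the Bergman function of $\omega_0$. The series for $B_k$ converges smoothly on compact sets. So finitely many homogeneous sections define a holomorphic immersion of a neighborhood of $K$ into a projective space. This map intertwines $\gamma_s$ with diagonal projective transformations, so by (iii) it is defined and is an immersion on all of $M$. Let $\omega_{FS}$ be the pull-back of the Fubini-Study form. Let $\ell=2+\log(1+|u|^2)$, with $u$ as in Theorem \ref{SZ}, and set
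$$\hat\omega=\omega_{FS}+\ddb(\ell-\log\ell)=\omega_{FS}+(1-\ell^{-1})\ddb\ell+\ell^{-2}\sqrt{-1}\,\p\ell\wedge\db\ell .$$
This invariant K\"ahler metric is complete, since the proper function $\log\ell$ has bounded gradient. Both $\omega_{FS}$ and $\ddb\ell$ are pulled back from projective spaces on which $Z$ corresponds to a linear vector field, and $Z\ell$ is bounded. Hence $Z$ has bounded length. All pointwise norms below are taken with respect to $\hat\omega$.

We will twice use the following consequence of the interior estimate for $\db$ and Rellich's theorem. If a sequence of functions or $(1,0)$ vector fields is bounded in $L^2_{loc}$, and its image under $\db$ tends to $0$ in $L^2_{loc}$, then the sequence is precompact in $L^2_{loc}$ and its limit points are holomorphic.

\begin{lem}\label{poincare}
Let $w\in C_c^\infty(M,\C)$ be invariant, and let $w_D$ be its mean over $D$ with respect to $\mu_0$. Then
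$$\int W|w-w_D|^2\,\nu_{k,t}\le C\int|\db w|^2\,\nu_{k,t}.$$
\end{lem}

\begin{proof}
Let $h=w-w_D$. Since $Yh=0$ we have $Xh=\bar Zh$, so $|Xh|\le C|\db h|$. By Lemma \ref{measure}(b),
$$\int m|h|^2\nu=\int X(|h|^2)\,\nu\le C\int|h||\db h|\,\nu .$$
Also $1\le W\le(n+2)m+(n+1)^2\mathbf 1_D$, by Lemma \ref{uniform}(b) and $m\ge-n$. Combining these facts with Lemma \ref{uniform}(a) and (c), we get
\begin{equation}\label{hardy}
\int W|h|^2\nu\le C\int|\db h|^2\nu+C\int_D|h|^2\mu_0 .
\end{equation}
If the lemma were false, there would be a sequence of such $h$, with varying $k$ and $t$, for which $\int_D|h|^2\mu_0=1$ and $\int|\db h|^2\nu\to0$. By \eqref{hardy} and Lemma \ref{uniform}, a subsequence converges in $L^2_{loc}(M)$ to an invariant holomorphic function $h_\infty$. Then $Xh_\infty=0$, so by (iii) $|h_\infty|$ attains its maximum on $K$. Thus $h_\infty$ is constant. But its mean over $D$ is $0$ and its norm in $L^2(D,\mu_0)$ is $1$, a contradiction.
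\end{proof}

The following lemma adapts Berndtsson's curvature formula \cite{Be} to our paths.

\begin{lem}\label{field}
There are smooth invariant $(1,0)$ vector fields $v_{k,t}$, depending continuously on $t$ in $L^2_{loc}$, such that
\begin{equation}\label{cont}
\int v_{k,t}(h)\,\nu_{k,t}=\int h\,\eta_{k,t}\,\nu_{k,t}\qquad\text{for all }h\in C_c^\infty(M),
\end{equation}
\begin{equation}\label{v}
\int|v_{k,t}|^2\nu_{k,t}\le C,\qquad\int|\db v_{k,t}|^2\nu_{k,t}\le F_k''(t).
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal H$ be the closure in $L^2(\nu)$ of the forms $\db w$, where $w\in C_c^\infty(M,\C)$ is invariant. By \eqref{eta} and Lemma \ref{poincare},
$$\Big|\int w\eta\,\nu\Big|\le C\int W|w-w_D|\,\nu\le C\Big(\int|\db w|^2\nu\Big)^{1/2}.$$
So there is a unique $A\in\mathcal H$ with $\int\langle\db w,A\rangle\nu=\int w\eta\,\nu$ for all such $w$, and its norm is at most $C$. For fixed $k$, the functions $\log(\nu_{k,t}/\nu_{k,0})$ and $\eta_{k,t}$ are bounded and Lipschitz in $t$, uniformly on $M$. Hence $\mathcal H$ does not depend on $t$, and the inner product, the functional and $A$ vary continuously with $t$.

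Averaging over $T$ shows that the identity defining $A$ holds for every $w\in C_c^\infty(M,\C)$. Thus $\db A=0$ and $\db^*A=\eta$ weakly, and $A$ is smooth by elliptic regularity. The field $v^\alpha=\hat g^{\alpha\bar\beta}A_{\bar\beta}$ satisfies \eqref{cont} and the first bound in \eqref{v}.

For the second bound, write $\mu_{k,t}=e^{-\psi}dV$ in a chart. For a smooth $(1,0)$ field $\zeta$ put
$$\delta\zeta=-\p_\alpha\zeta^\alpha+\psi_\alpha\zeta^\alpha,\qquad\mathcal Q(\zeta)=\p_{\bar\beta}\zeta^\alpha\,\overline{\p_{\bar\alpha}\zeta^\beta}.$$
Both are independent of the chart, and \eqref{cont} says that $\delta v=\eta$. Let $\zeta$ have compact support. Integrating by parts twice gives the Bochner-Kodaira identity
$$\int|\delta\zeta|^2\nu=\int\big(\psi_{\alpha\bar\beta}\zeta^\alpha\overline{\zeta^\beta}+\mathcal Q(\zeta)\big)\nu .$$
If $t=\tau+\bar\tau$, then up to a constant $\psi=\frac1k\log\sum_j|e^{kc_j\tau}\sigma_j(z)|^2$, where $\sigma_j(z)$ is the coefficient of $\sigma_j$ in the chart. This is plurisubharmonic in $(z,\tau)$. Evaluating its Levi form on $\p_\tau-\zeta$ gives
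$$\ddot\vp-2\re\zeta(\eta)+\psi_{\alpha\bar\beta}\zeta^\alpha\overline{\zeta^\beta}\ge0 .$$
We integrate this, using $\int\zeta(\eta)\nu=\int\eta\,\delta\zeta\,\nu$, the Bochner-Kodaira identity and \eqref{F}. The result is
\begin{equation}\label{BK}
\int\mathcal Q(\zeta)\,\nu\le F''+\int|\delta\zeta-\eta|^2\nu .
\end{equation}

Since $\hat\omega$ is complete, there are cut-off functions $0\le\theta_l\le1$, equal to $1$ on compact sets exhausting $M$, with $\sup|d\theta_l|\to0$. Take $\zeta=\theta_lv$. Then $\delta\zeta=\theta_l\eta-v(\theta_l)\to\eta$ in $L^2(\nu)$. In normal coordinates for $\hat\omega$ at a point, $\mathcal Q(\zeta)$ is $|\db\zeta|^2$ minus twice the squared norm of the skew-symmetric part of the matrix $(\p_{\bar\beta}\zeta^\alpha)$. The matrix $(\p_{\bar\beta}v^\alpha)$ is symmetric because $\db A=0$. Hence
$$\mathcal Q(\theta_lv)\ge|\db(\theta_lv)|^2-2|\db\theta_l|^2|v|^2 .$$
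Letting $l\to\infty$ in \eqref{BK} and applying Fatou's lemma completes the proof.
\end{proof}

The last ingredient, which is needed only for part (b) of Theorem \ref{main}, was recently proved by Conlon and Deruelle.

\begin{thm}[{\cite[Theorem A]{CD2}}]\label{CD}
The soliton vector fields of two complete shrinking gradient K\"ahler-Ricci solitons on $M$ agree up to push-forward by a biholomorphism of $M$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{CD}, part (b) follows from part (a), which we now prove.

Let $\mathfrak g$ be the space of invariant holomorphic vector fields on $M$. These are the holomorphic fields which commute with $Z$, so they are preserved by $\gamma_s$. This has two consequences. First, $\sup_{\{\rho\le e\}}|\xi|\le C\sup_K|\xi|$ for $\xi\in\mathfrak g$, so $\mathfrak g$ is finite dimensional by Montel's theorem. Second, $\xi(\log\rho)$ is constant along the orbits of $\gamma_s$, so
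\begin{equation}\label{complete}
|\xi(\log\rho)|\le C\sup_K|\xi|\quad\text{on }\{\rho>0\}.
\end{equation}

Let $\xi_{k,t}\in\mathfrak g$ be the orthogonal projection of $v_{k,t}$ onto $\mathfrak g$ in $L^2(K,\mu_0)$. It is continuous in $t$, and it stays in a bounded subset of $\mathfrak g$ by \eqref{v} and Lemma \ref{uniform}. By \eqref{v} and Lemma \ref{slope}, $F_k''\ge0$ and $\int_0^1F_k''\,dt\to0$. After passing to a subsequence, $F_k''(t)\to0$ for almost every $t$. For such $t$ the sequence $v_{k,t}$ is precompact in $L^2_{loc}$ and all its limit points lie in $\mathfrak g$. Hence $v_{k,t}-\xi_{k,t}\to0$ in $L^2_{loc}$. By dominated convergence,
\begin{equation}\label{close}
\int_0^1\!\!\int_Q|v_{k,t}-\xi_{k,t}|\,\nu_{k,t}\,dt\to0\quad\text{for every compact set }Q.
\end{equation}

Let $\Phi_{k,t}$ be the flow of the time dependent field $-\re\xi_{k,t}$, with $\Phi_{k,0}=\mathrm{id}$. By \eqref{complete}, $\max(1,\rho)$ changes by a bounded factor along its trajectories. So $\Phi_{k,t}$ exists on all of $M$ for $0\le t\le1$, and it is a biholomorphism commuting with $\gamma_s$. By Gronwall's inequality, $\Phi_{k,t}$ and its inverse are bounded in $C^1$ on compact sets, uniformly in $k$ and $t$. Passing to a further subsequence, $\Phi_{k,1}$ and $\Phi_{k,1}^{-1}$ converge locally uniformly to $\Phi$ and $\Phi^{-1}$, where $\Phi$ is a biholomorphism preserving $Z$.

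Let $h\in C_c^\infty(M,\R)$ and $h_{k,t}=h\circ\Phi_{k,t}^{-1}$. These functions are supported in a fixed compact set, their gradients are uniformly bounded, and $\dot h_{k,t}=(\re\xi_{k,t})h_{k,t}$. By \eqref{F} and the real part of \eqref{cont},
$$\frac d{dt}\int h_{k,t}\,\nu_{k,t}=\int\big(\re(\xi_{k,t}-v_{k,t})\big)h_{k,t}\;\nu_{k,t}.$$
Integrating in $t$ and using \eqref{close}, we find
$$\int h\circ\Phi_{k,1}^{-1}\,\nu_{k,1}-\int h\,\nu_{k,0}\to0 .$$
Now $\nu_{k,i}\to\mu_i/\!\int\mu_i$ locally uniformly, and the two total masses agree by Lemma \ref{slope}. Thus $\int h\circ\Phi^{-1}\mu_1=\int h\,\mu_0$ for all $h$, which means that $\Phi^*\mu_1=\mu_0$. Since $\omega_i$ is the curvature of $\mu_i$, we conclude that $\Phi^*\omega_1=\omega_0$.
\end{proof}

\begin{rem}
For non-compact $M$, uniqueness is part of the conjectural correspondence between shrinking solitons and K-stability in \cite{SZ}, and it was known in special cases. Conlon, Deruelle and Sun \cite{CDS} treated $\C^n$ and certain line bundles over projective space under a curvature bound. Cifarelli \cite{Ci} treated toric solitons, and Esparza \cite{Es} treated asymptotically conical ones. Conlon and Deruelle \cite{CD1} showed that a soliton on a resolution of a K\"ahler cone is always asymptotically conical, and so obtained uniqueness on such manifolds. In complex dimension two there is a full classification; see \cite{BCCD,LW}. Theorem \ref{main} needs none of these restrictions. For example, let $N$ be any compact manifold carrying a shrinking K\"ahler-Ricci soliton. Then its product with the flat Gaussian soliton is, up to biholomorphism, the only complete shrinking gradient K\"ahler-Ricci soliton on $N\times\C^l$.
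\end{rem}

\begin{rem}
The plan of deducing uniqueness from the equality case in the convexity of $F$ is Berndtsson's \cite{Be}. It was developed for solitons on compact varieties by Berman and Witt Nystr\"om \cite{BW}, who also use sums over weight spaces, and convexity of the Ding functional underlies \cite{Ci,Es} as well. The paths $\vp_{k,t}$ are truncated versions of the Bergman geodesics of Phong and Sturm \cite{PS}. Lemma \ref{slope} is modelled on the relation found in \cite{Be2} between the numbers $c_j$ and the velocity of a geodesic. Lemma \ref{growth} is a growth estimate of the kind known for eigenfunctions of drift Laplacians \cite{CM}. What the contraction (i)--(iii) adds is the bound \eqref{c} and the uniform estimates of Lemmas \ref{uniform} and \ref{poincare}. These take the place of any knowledge of the two metrics at infinity, and no geodesic between them has to be constructed.
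\end{rem}

\end{document}
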